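\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ii}{\mathrm i}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\bD}{\mathbf D}
\newcommand{\bx}{\mathbf x}
\newcommand{\bd}{\mathbf d}
\newcommand{\Sine}{\mathrm{Sine}_1}

\begin{document}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{center}
{\Large On the universality of local spectral statistics for random matrices with entries from a stationary random field}

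\bigskip\textbf{Abstract}
\end{center}

We consider symmetric matrices filled with a stationary, weakly mixing random field with finite variance. We prove that if the value of the field at one site is not a function of its values at the other sites, then the bulk eigenvalue statistics, averaged in energy, are those of the Gaussian orthogonal ensemble. No rate of decay of the dependence is assumed, and no moment beyond the second. The empirical spectral distribution is not required to converge, but all its limit points have a density in $L^3$. The results apply to non linear ARCH($\infty$) fields, to the Ising model at every temperature, and to arbitrarily small independent perturbations of any weakly mixing field with finite variance.

\section{Introduction}

Universality for large symmetric random matrices has a global form, of which the semicircle law is the model, and a local form. The local form was conjectured by Wigner, Dyson and Mehta. It says that, on the scale of their spacing, the eigenvalues behave like those of the Gaussian orthogonal ensemble (GOE). For independent entries it was established by Erd\H{o}s, Schlein and Yau (2011), Tao and Vu (2011) and others. Aggarwal (2019) reduced the moment assumption to order $2+\varepsilon$.

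For dependent entries the two forms have been obtained under very different hypotheses. Merlev\`ede, Peligrad and Peligrad (2013) proved the semicircle law for stationary fields of martingale differences, assuming only two moments and a qualitative condition on the conditional variance. Banna, Merlev\`ede and Peligrad (2015) found the spectral limit for square integrable functions of an i.i.d. field, again with no rate of decay of the dependence. Local universality was proved by Che (2017) for dependence of finite range, and by Ajanki, Erd\H{o}s and Kr\"uger (2019) and Erd\H{o}s, Kr\"uger and Schr\"oder (2019) for decaying correlations; see also Erd\H{o}s, Henheik and Riabov (2024). These local results require moments of all orders and quantitative bounds on the dependence. Even for the location of the spectrum, the recent work of Banna, Dabo and Merlev\`ede (2026) assumes exponential decay.

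The aim of this paper is to prove the local form under hypotheses as soft as those of the global theory. Apart from finite variance and weak mixing, we ask only that the field cannot be interpolated without error at a single site. Long memory is allowed, the entries may be discrete, and they need not be martingale differences or functions of independent variables.

Our proof uses neither Dyson Brownian motion nor a self-consistent equation for the spectral limit. The interpolation errors of the field form a matrix $\bD$ which satisfies an integration by parts formula, in the manner of Khorunzhy, Khoruzhenko and Pastur (1996). This matrix plays the part of Voiculescu's (1998) conjugate variable, and our $L^3$ bound is the analogue of his bound for the free Fisher information. We first show that the diagonal of $\bD$ in the eigenbasis varies slowly with the energy. We then control the resolvent at small scales by stopping it along a planar Brownian motion. These two facts give the GOE loop equations for every local limit.

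That loop equations characterize local statistics is the theme of Bourgade and Huang (2026). We prove the stationary case that we need. That proof combines moment bounds in the style of Bourgade, Mody and Pain (2022), Gibbs equations as in Dereudre, Hardy, Lebl\'e and Ma\"ida (2021), and a transport argument related to Erbar, Huesmann and Lebl\'e (2021).

Section 2 contains the results and a discussion of the hypotheses, and Section 3 gives examples. The main proofs are in Section 4. They rely on three technical results which are proved in Section 5.

We write $\tr=n^{-1}\Tr$, and $\langle a,b\rangle=\sum_ja_jb_j$ with no complex conjugation. Constants $C$ do not depend on $n$. Random variables $U_n$ are called asymptotically uniformly integrable (a.u.i.) if $\lim_{L\to\infty}\limsup_n\E(|U_n|;|U_n|>L)=0$.

\section{Results}

Let $(X_u)_{u\in\Z^2}$ be a strictly stationary real-valued random field. We impose three conditions:
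\begin{gather}
\E X_0^2<\infty,\label{A1}\\
\text{each of the two coordinate shifts is weakly mixing,}\label{A2}\\
\Delta^2:=\E\big(X_0-\E(X_0\mid X_u,\ u\neq0)\big)^2>0.\label{A3}
\end{gather}
Condition \eqref{A2} holds for every field that is mixing in the sense of ergodic theory. This includes the functions of an i.i.d. field and the fields with trivial tail. Condition \eqref{A3} says that $X_0$ is not almost surely equal to a function of the other variables.

Let $H=H_n$ be the symmetric matrix with $H_{ij}=n^{-1/2}X_{ij}$ for $1\le j\le i\le n$. Its eigenvalues are $\lambda_1\le\dots\le\lambda_n$, and $\mu_n=n^{-1}\sum_k\delta_{\lambda_k}$. By \eqref{A1} the random measures $\mu_n$ are tight, so every subsequence has a further subsequence along which they converge in distribution.

We denote by $\Sine(\rho)$ the bulk limit of the GOE point process with intensity $\rho$. It is stationary and ergodic, and $\Sine(0)$ is the empty process. Point processes are given the vague topology.

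\begin{theorem}\label{main}
Assume \eqref{A1}--\eqref{A3}, and let $\mu_n$ converge in distribution to $\mu$ along a subsequence. Then $\mu$ has almost surely a density $\rho$, and
\[
\E\int\rho^3\le\frac{3}{4\pi^2\Delta^2}.
\]
Let $E$ be a real random variable that has a density and is independent of the field. Along the same subsequence,
\[
\Big(\mu_n,\ E,\ \sum_{k=1}^n\delta_{n(\lambda_k-E)}\Big)\Rightarrow(\mu,E,\Xi),
\]
where the conditional law of $\Xi$ given $(\mu,E)$ is $\Sine(\rho(E))$.
\end{theorem}

The $L^3$ bound is an equality for i.i.d. entries. Statistics that do not involve the density converge along the whole sequence. Let
\[
r_k=\frac{\lambda_{k+2}-\lambda_{k+1}}{\lambda_{k+1}-\lambda_k},
\]
with $r_k=1$ if one of the two gaps vanishes.

\begin{theorem}\label{ratios}
Assume \eqref{A1}--\eqref{A3}. For every $p\ge1$ and every bounded continuous function $O$ on $(0,\infty)^p$,
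\[
\frac1n\sum_{k=1}^{n-p-1}O(r_k,\dots,r_{k+p-1})\to O_{\rm GOE}\quad\text{in probability,}
\]
where $O_{\rm GOE}$ is the limit of the same average for the GOE.
\end{theorem}

\begin{corollary}\label{gaps}
Assume \eqref{A1}--\eqref{A3}, and that $\mu_n$ converges in probability to a nonrandom measure, with density $\rho$. Let $\nu_1$ be the Gaudin--Mehta spacing law of $\Sine(1)$. For every bounded continuous $O$,
\[
\frac1n\sum_{k<n}O\big(\lambda_k,n(\lambda_{k+1}-\lambda_k)\big)\to\iint O\Big(x,\frac t{\rho(x)}\Big)\rho(x)\,dx\,\nu_1(dt)\quad\text{in probability.}
\]
\end{corollary}

\begin{remark}
Condition \eqref{A2} cannot be replaced by ergodicity. Take $X_{ij}=\varepsilon_{ij}\mathbf 1\{i+j+U\text{ is even}\}$, with i.i.d. standard Gaussian $\varepsilon_{ij}$ and an independent $U$ uniform on $\{0,1\}$. When $U=0$, the matrix is a direct sum of two independent Wigner matrices, and the local limit is a superposition of two sine processes.

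Condition \eqref{A3} cannot be dropped. Take $X_{ij}=Y_{i+j}$, where $Y$ is a centered stationary Gaussian sequence with continuous singular spectral measure. Then \eqref{A1} and \eqref{A2} hold. By Szeg\H{o}'s theorem, $o(n)$ eigenvalues of the covariance matrix of a row carry all but a vanishing fraction of its trace. Hence $\mu_n\to\delta_0$.
\end{remark}

\begin{remark}
We do not treat a fixed energy, the spectral edge, or rates of convergence. Condition \eqref{A3} can fail for a function of an i.i.d. field, and we do not claim that it is necessary.
\end{remark}

\section{Applications}

\textbf{Example 1.} Consider the non linear ARCH($\infty$) field
\[
X_u=\varepsilon_uV_u,\qquad V_u=c+\sum_{v>_{\rm lex}0}g_v(X_{u-v}),
\]
from Example 1 of Merlev\`ede, Peligrad and Peligrad (2013). Here $c>0$, the $\varepsilon_u$ are i.i.d. and centered with variance one, and $g_v$ is $\alpha_v$-Lipschitz with $\sum_v\alpha_v<1$. The stationary solution is a square integrable function of $(\varepsilon_u)$ (Doukhan and Truquet, 2007), so \eqref{A1} and \eqref{A2} hold.

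Assume in addition that $g_v\ge0$, and that $\varepsilon_0$ has an absolutely continuous density $f$ with $\int(1+x^2)f'^2/f<\infty$. This allows Gaussian innovations, and Student innovations with more than two degrees of freedom.

To check \eqref{A3}, solve the equation in the box $[-L,L]^2$ with zero values outside. The solution $X^L$ has the density $\prod_uV_u^{-1}f(x_u/V_u)$. Minus the logarithmic derivative of this density in $x_0$ is
\[
S=-\frac1{V_0}\frac{f'}f(\varepsilon_0)+\sum_{u>_{\rm lex}0}\frac{g_u'(X^L_0)}{V_u}\Big(1+\varepsilon_u\frac{f'}f(\varepsilon_u)\Big),
\]
and $\|S\|_2\le C$ uniformly in $L$. Let $\Phi$ be a bounded continuous function of finitely many other coordinates. Integration by parts gives
\[
1=\E\big(S(X_0^L-\Phi(X^L))\big)\le C\|X_0^L-\Phi(X^L)\|_2 .
\]
The contraction property $\sum\alpha_v<1$ implies $X_u^L\to X_u$ in $L^2$. Hence $\Delta\ge1/C$. The cited paper shows that $\mu_n$ converges to a semicircle law, and Corollary \ref{gaps} now gives the law of the spacings.

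\medskip
\textbf{Example 2.} Let the field take finitely many values, at least two. Suppose that its law is a translation invariant extremal Gibbs measure for an absolutely summable potential. The tail is trivial, so the field is mixing (Georgii, 1988). The conditional law of $X_0$ given the other variables charges every value, so \eqref{A3} holds. The theorems therefore apply to the plus state of the planar Ising model at every positive temperature. This includes the critical one, where the covariances are not summable.

\medskip
\textbf{Example 3.} Let $Y$ be any field satisfying \eqref{A1} and \eqref{A2}. Let $(\varepsilon_u)$ be an independent field of nonconstant i.i.d. variables with finite variance. Then $X=Y+\varepsilon$ satisfies \eqref{A1}--\eqref{A3}, however small or rare the noise is.

A Gaussian field with spectral density $f$ satisfies the three conditions when $1/f$ is integrable, by Kolmogorov's interpolation formula. No continuity or upper bound on $f$ is needed.

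\section{Proofs}

\subsection{Preliminaries}

For $K>0$ put
\[
\mathcal G_u=\sigma\big(X_v,\ v\ne u;\ X_u\mathbf 1_{\{|X_u|>K\}}\big),\qquad D_u=X_u-\E(X_u\mid\mathcal G_u).
\]
Then $|D_u|\le2K$, and $\E D_0^2\to\Delta^2$ as $K\to\infty$. We fix $K$ with $\E D_0^2>0$ and rescale the field so that $\E D_0^2=1$.

The variable $X_u-D_u$ is $\mathcal G_u$-measurable. By Taylor's formula, a bounded function $\Phi$ of the field which is twice differentiable in $X_u$ satisfies
\begin{equation}\label{stein}
\big|\E(D_u\Phi)-\E(D_u^2\,\partial_u\Phi)\big|\le C\,\E\sup|\partial_u^2\Phi| .
\end{equation}
The supremum is over the displacements of $X_u$ by at most $2K$.

From now on $D_{ij}=D_{ji}$ for $i<j$, and $D_{ii}=0$. Let $\bD=(n^{-1/2}D_{ij})$ and $W=(D_{ij}^2-1)$. Let $I,J$ be uniform on $\{1,\dots,n\}$ and independent of everything else. Lemma \ref{cut} shows that $\E\|W\|^2=o(n^2)$. By truncation it follows that, if $v_1,\dots,v_n$ do not depend on $I$ and $v_J$ is a.u.i., then
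\begin{equation}\label{avg}
\frac1n\sum_jW_{Ij}v_j\to0\quad\text{in }L^1.
\end{equation}

Let $G(z)=(H-z)^{-1}$ and $m=\tr G$, and let $\psi_k$ be orthonormal eigenvectors of $H$. For a given $i$, let $\bx$ and $\bd$ be the $i$th rows of $H$ and $\bD$ with the diagonal entry removed. Let $R(z)$ be the resolvent of the minor obtained by deleting row and column $i$, padded with zeros. Define
\[
\sigma_i=\langle\bx,R\bx\rangle,\quad y_i=\langle\bd,R\bx\rangle,\quad q_i=\langle\bd,R\bd\rangle,\quad p_i=(\bD G)_{ii},\quad\bar y_i=\frac1n\sum_jD_{ij}^2G_{jj}.
\]
For $j\ne i$, the Schur complement formula gives
\begin{equation}\label{schur}
G_{ii}=\frac1{H_{ii}-z-\sigma_i},\quad G_{ji}=-G_{ii}(R\bx)_j,\quad R_{jj}=G_{jj}-\frac{G_{ij}^2}{G_{ii}},\quad p_i=-G_{ii}y_i .
\end{equation}
The identity $G^*G=\im G/\im z$ and the Cauchy--Schwarz inequality give
\begin{equation}\label{CS}
\sum_{j\ne i}|R_{jj}-G_{jj}|\le\frac1{\im z},\qquad(\im y_i)^2\le\im\sigma_i\,\im q_i,\qquad(\im p_i)^2\le\im G_{ii}\,\im\langle\bd,G\bd\rangle .
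\end{equation}

Given $\eta_n>0$, let $Z_t$ be an independent planar Brownian motion started at $\ii(1+\eta_n)$. Let $\tau$ be the time at which it reaches the height $\eta_n$. Then $Z_\tau=E+\ii\eta_n$, where $E$ has the standard Cauchy law. It suffices to prove Theorem \ref{main} for this $E$, since any other law with a density is absolutely continuous with respect to it.

For an analytic function $F$ we write $F_t=F(Z_t)$. Given the field and the indices, the processes we use are bounded stochastic integrals against $dZ$. So $F_t$ and $F_t^2$ are martingales. For every stopping time $T\le\tau$ this gives
\begin{equation}\label{conf}
\E|F_T|^2\le\E|F_0|^2+2\E(\im F_T)^2,\qquad L\,\P\Big(\sup_{t\le T}|F_t|\ge L\Big)\le\E|F_0|+2\E|\im F_T| .
\end{equation}
The first inequality also holds with $\re F_T$ in place of $\im F_T$. The second is Kolmogorov's inequality. It follows from the first, applied conditionally on the field and the indices, by stopping when $|F|$ reaches $L$.

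In particular, let $F(z)=\langle a,(A-z)^{-1}b\rangle$ with $A,a,b$ real and $A$ symmetric. Uniformly in $\eta>0$,
\begin{equation}\label{weak}
\E|\im F(E+\ii\eta)|\le\E(|a||b|),\qquad\P(|F(E+\ii\eta)|\ge L)\le3\,\E(|a||b|)/L .
\end{equation}

\subsection{Estimates on the global scale}

Put $h_k=\langle\psi_k,\bD\psi_k\rangle$ and $\xi_\eta(x)=-2\re m(x+2\ii\eta)$.

\begin{proposition}\label{macro}
For every $\eta>0$ we have $\limsup_n\E\int(\im m(t+\ii\eta))^3dt\le3\pi/4$. Moreover
\begin{equation}\label{QE}
\lim_{\eta\to0}\limsup_{n\to\infty}\E\,\frac1n\sum_k\big(h_k-\xi_\eta(\lambda_k)\big)^2=0 .
\end{equation}
\end{proposition}

\noindent\textbf{Proof.} Fix $\eta$ and let $z=t+\ii\eta$. Integrals are over $t\in\R$. Given $\varepsilon>0$, choose a bounded function $D_0'$ of finitely many $X_v$ with $\|D_0-D_0'\|_2\le\varepsilon$. Build a matrix $B$ from its translates in the same way as $\bD$, and set $\Gamma=GBG^*$. We claim that
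\begin{gather}
\E\int\re m\;\im(\tr\bD G+m^2)\,dt\to0,\label{M1}\\
\Big|\E\int(\tr\bD\Gamma+2\re m\,\tr\Gamma)\,dt\Big|\le C_{D'}\,\E\int(\tr|G|)^2dt+o(1).\label{M2}
\end{gather}

For \eqref{M2}, write $\tr\bD\Gamma=n^{-3/2}\sum_{i\ne j}D_{ij}\Gamma_{ji}$. In the term $(i,j)$, first delete from $B$ the boundedly many entries that depend on the corresponding variable $X_u$. Since $2|G_{ab}|\le|G|_{aa}+|G|_{bb}$, the total cost is at most $C_{D'}\big((\tr|G|)^2+n^{-1}\tr|G|^2\big)$.

Now apply \eqref{stein}. The numbers $\gamma_a=|Ge_a|^2+|BG^*e_a|^2$ satisfy $\int\sum_a\gamma_a\,dt\le Cn$. A bounded displacement of $X_u$ replaces $Ge_i$ and $Ge_j$ by combinations of these two vectors with bounded coefficients. So the second derivative in \eqref{stein} is $O(n^{-1}(\gamma_i+\gamma_j))$. Restoring $B$ in the first derivative makes an error of the same order. After summation and integration these errors are $O(n^{-1/2})$. What remains is
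\[
-\frac1{n^2}\sum_{i\ne j}D_{ij}^2\big(G_{jj}\Gamma_{ii}+\Gamma_{jj}\bar G_{ii}+G_{ji}\Gamma_{ji}+\Gamma_{ji}\bar G_{ji}\big).
\]
The last two products contribute $O(1/n)$ to the integral. In the first two, replacing $D_{ij}^2$ by $1$ costs $O(\|W\|/n)$. This proves \eqref{M2}.

The proof of \eqref{M1} is the same computation with $\Phi=\re m\,\im G_{ji}$. No deletion is needed, and the derivatives of $m$ are $O(n^{-3/2})$.

By the Poisson formula,
\[
\xi_\eta(x)=-\frac2\pi\int\re m(z)\,\im\frac1{x-z}\,dt .
\]
Set $A_n=\frac4\pi\int(\re m)^2\im m\,dt$. Jensen's inequality gives $\tr\xi_\eta(H)^2\le A_n$, and \eqref{M1} says that
\[
\E\tr\bD\xi_\eta(H)=\E A_n+o(1).
\]
As $\E\tr\bD^2\le1$, we get $\limsup\E A_n\le1$. Since $\int m^3dt=0$, we also have $A_n=\frac4{3\pi}\int(\im m)^3dt$. This is the first assertion. In particular, limit points of $\mu_n$ have almost surely no atoms.

For real symmetric matrices consider the form
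\[
[A,A']=\frac\eta\pi\int\tr(AGA'G^*)\,dt=\frac1n\sum_{k,l}\frac{4\eta^2\,\langle\psi_k,A\psi_l\rangle\langle\psi_k,A'\psi_l\rangle}{(\lambda_k-\lambda_l)^2+4\eta^2}.
\]
It satisfies $n^{-1}\sum h_k^2\le[\bD,\bD]$ and $0\le[A,A]\le\tr A^2$. Multiplying \eqref{M2} by $\eta/\pi$ gives
\[
\big|\E[\bD,B]-\E\tr B\xi_\eta(H)\big|\le C_{D'}\,\E\iint\kappa\Big(\frac{x-x'}\eta\Big)\mu_n(dx)\mu_n(dx')+o(1).
\]
Here $\kappa(x)=\int|t-\ii|^{-1}|t-x-\ii|^{-1}dt$ is bounded and vanishes at infinity. Because there are no atoms in the limit, the right side tends to zero as $n\to\infty$ and then $\eta\to0$.

Replacing $B$ by $\bD$ on the left costs $2\varepsilon+o(1)$. Hence $\E\,n^{-1}\sum h_k^2\le\E A_n+2\varepsilon$, up to an error that vanishes in this double limit. Expanding the square in \eqref{QE} completes the proof. $\lozenge$

\medskip
By Fatou's lemma, the Poisson integrals of $\mu$ are almost surely bounded in $L^3$. So $\mu$ has a density $\rho$ with $\E\int\rho^3\le3/(4\pi^2)$. Undoing the rescaling and letting $K\to\infty$ proves the first part of Theorem \ref{main}. We denote by $m_\mu(E)$ the boundary value of the Stieltjes transform of $\mu$, so that $\im m_\mu(E)=\pi\rho(E)$.

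\subsection{The resolvent at small scales}

\begin{proposition}\label{local}
Let $\eta_n\to0$ with $n\eta_n\to\infty$, and put $z_n=E+\ii\eta_n$.

(a) $\im G_{II}(z_n)$ is a.u.i., and $y_I(z_n)-m(z_n)\to0$ in probability.

(b) $(\mu_n,E,m(z_n))\Rightarrow(\mu,E,m_\mu(E))$ along the subsequence of Theorem \ref{main}.

(c) $\im G_{JJ}(E+\ii/n)$ and $\im R_{JJ}(E+\ii/n)$ are a.u.i., where $R$ refers to the row $I$.
\end{proposition}

\noindent\textbf{Proof.} Fix $M>1$. Let $T$ be the first time at which $|m_t|\ge M$, or $\im m_t\le1/M$, or $t=\tau$. Lemma \ref{row} and \eqref{conf} show that
\begin{equation}\label{ysup}
\sup_{t\le\tau}|(y_I-\bar y_I)_t|\to0\quad\text{in probability.}
\end{equation}

\emph{Step 1: $(\im G_{II})_T$ is a.u.i.} Let $L>1$, and let $T_i$ be the first time at which $|G_{ii}|\ge L$. Put
\[
g_i(t)=G_{ii}(Z_{t\wedge T_i}),\qquad\bar g=\frac1n\sum_ig_i,\qquad\pi_t=\frac1n\#\{i:T_i\le t\}.
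\]
Let $\delta=(2M(1+4K^2))^{-1}$. Let $S$ be the minimum of $T$ and the first time at which $L\pi_t\ge\delta$ or $|m_t-\bar g(t)|\ge\delta$. For $t<S$ and every $i$,
\[
\im(\bar y_i)_t\ge\frac1n\sum_jD_{ij}^2\im g_j(t)-4K^2L\pi_t\ge\frac1{2M}-\Big|\frac1n\sum_jW_{ij}g_j(t)\Big| .
\]
For $i=I$, the supremum over $t$ of the last term tends to zero in $L^2$, by Doob's inequality and Lemma \ref{cut}. So, by \eqref{ysup} and continuity, outside an event of vanishing probability we have either $S=0$ or $\im y_I\ge1/(4M)$ on $[0,S]$.

By \eqref{schur} and \eqref{CS},
\[
|G_{ii}|\le\frac1{\im\sigma_i}\le\frac{\im q_i}{(\im y_i)^2}.
\]
Outside the exceptional event, $T_I\le S$ therefore forces $\im q_I\ge L/(16M^2)$ at the time $T_I$.

Take $\varepsilon$ and $C_\varepsilon$ as in Lemma \ref{row}, and $L\ge32M^3C_\varepsilon$. The submartingale $(\im q_I-C_\varepsilon\im m)^+$ then reaches $L/(32M^2)$. By Doob's inequality, $\kappa_n:=L\,\P(T_I\le S)$ satisfies $\limsup\kappa_n\le32M^2\varepsilon$.

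Optional stopping gives $\E|\im(m-\bar g)_S|\le2\kappa_n$, and $\E(L\pi_S)=\kappa_n$. By \eqref{conf} and Markov's inequality, $\P(S<T)\le5\kappa_n/\delta$. The times $S$ and $T$ do not depend on $I$. Hence
\[
\E\big((\im G_{II})_T;\,T_I\le T\big)\le\E\big((\im G_{II})_T;\,T_I\le S\big)+\E(\im m_T;\,S<T)\le\kappa_n+\frac{5M\kappa_n}\delta .
\]
As $\varepsilon$ is arbitrary, Step 1 is proved.

It follows from \eqref{CS} that $(\im p_I)_T$ is a.u.i. as well. Moreover \eqref{avg}, \eqref{conf} and \eqref{ysup} give
\begin{equation}\label{ym}
\sup_{t\le T}|(y_I-m)_t|\to0\quad\text{in probability.}
\end{equation}

\emph{Step 2: $(m^2+\tr\bD G)_{T'}\to0$ in probability, for stopping times $T'\le T$ that do not depend on $I$.} Let $S_i$ be the minimum of $T'$ and the first time at which $\max(|G_{ii}|,|p_i|)\ge L$. Limits in this step are taken as $n\to\infty$ and then $L\to\infty$.

The imaginary parts of $G_{II}$ and $p_I$ at the time $S_I$ are bounded by $L$. They are also conditional expectations of a.u.i. variables, so their second moments are $o(L)$. The first inequality in \eqref{conf} gives $L\,\P(S_I<T')\to0$. The second then shows that
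\[
m_{T'}-\frac1n\sum_i(G_{ii})_{S_i}\to0,\qquad(\tr\bD G)_{T'}-\frac1n\sum_i(p_i)_{S_i}\to0\quad\text{in probability.}
\]
The quantity $(p_i)_{S_i}+m_{T'}(G_{ii})_{S_i}$ is bounded by $(1+M)L$. When $S_i=T'$, it equals $((m-y_i)G_{ii})_{T'}$. By \eqref{ym} its average over $i$ tends to zero, and Step 2 follows.

\emph{Step 3: $m$ does not move near the real axis.} Let $\tau_\gamma$ be the time at which $Z$ reaches the height $\gamma+\eta_n$. Let $T'$ be $T$ or $T\wedge\tau_\gamma$. We have
\[
\im\tr\bD G=\frac1n\sum_kh_k\im\frac1{\lambda_k-z}.
\]
At the time $T'$, replacing $h_k$ by $\xi_\eta(\lambda_k)$ costs at most $\E\,n^{-1}\sum|h_k-\xi_\eta(\lambda_k)|$ in $L^1$.

The function $\xi_\eta$ is bounded and Lipschitz, with constants depending only on $\eta$. On $\{T>\tau_\gamma\}$, the point $Z_{T'}$ is close to $E$ when $\gamma$ is small. On this event we may therefore replace $\xi_\eta(\lambda_k)$ by $\xi_\eta(E)$.

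Take imaginary parts in Step 2 and divide by $\im m\ge1/M$. We find that $2\re m_{T'}+\xi_\eta(E)\to0$ in probability on $\{T>\tau_\gamma\}$, as $n\to\infty$, $\gamma\to0$ and $\eta\to0$ in this order. This holds for both choices of $T'$. So the real part of the bounded variable $m_T-m_{T\wedge\tau_\gamma}$ tends to zero. By \eqref{conf},
\begin{equation}\label{still}
\lim_{\gamma\to0}\limsup_{n\to\infty}\E|m_T-m_{T\wedge\tau_\gamma}|^2=0 .
\end{equation}

\emph{Step 4: removing the stopping.} By Proposition \ref{macro} and \eqref{conf}, $\limsup_n\E|m_{\tau_\gamma}|^2\le C$ uniformly in $\gamma\le1/2$. By \eqref{still}, $\limsup_n\E|m_T|^2\le C$ uniformly in $M$. Therefore
\[
\limsup_n\E(\im m_T;\,T<\tau)\le\frac1M+M\limsup_n\P(|m_T|\ge M)\le\frac CM .
\]
The expectation on the left equals $\E((\im G_{II})_\tau;\,T<\tau)$. Together with Step 1, this proves that $\im G_{II}(z_n)$ is a.u.i. The rest of (a) follows in the same way as \eqref{ym}.

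Next, $\limsup_n\E|\im(m_\tau-m_{\tau_\gamma})|$ is at most $\limsup_n\E|m_T-m_{T\wedge\tau_\gamma}|+C/M$. By \eqref{still} and \eqref{conf}, $m_\tau-m_{\tau_\gamma}\to0$ in probability as $n\to\infty$ and then $\gamma\to0$. For fixed $\gamma$, we can pass to the limit $\mu_n\Rightarrow\mu$ in $m_{\tau_\gamma}$. The Stieltjes transform of $\mu$ converges along the Brownian path to its boundary value. This proves (b).

\emph{Step 5: proof of (c).} Let $\omega$ be the spectral measure of $e_J$, either for $H$ or for the minor. Put
\[
f_\ell(x)=\im\int\frac{\omega(d\lambda)}{\lambda-x-\ii\ell/n}.
\]
By (a) and \eqref{CS}, $f_{\ell_n}(E)$ is a.u.i. whenever $\ell_n\to\infty$ and $\ell_n=o(n)$. By a diagonal argument, for each $\varepsilon>0$ there are fixed $\ell$ and $L$ such that $\limsup_n\E(f_\ell(E);f_\ell(E)>L)\le\varepsilon$.

Write $\omega=\omega_1+\omega_2$, where $\omega_1$ is the restriction of $\omega$ to $\{f_\ell\le4L\}$. The measure $\omega_1$ gives mass at most $CL\ell/n$ to each interval of length $\ell/n$. So it contributes at most $CL\ell$ to $f_1$.

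By Harnack's inequality, $f_\ell>L$ within distance $\ell/n$ of every atom of $\omega_2$. So the contribution of $\omega_2$ to $\E f_1(E)$ is at most $C\,\E(f_\ell(E);f_\ell(E)>L)$. This proves (c). $\lozenge$

\subsection{The loop equation}

For $\zeta\notin\R$ put $z=E+\zeta/n$, and regard
\[
m,\quad n^{-1}\Tr R,\quad G_{II},\quad\sigma_I,\quad y_I,\quad q_I,\quad p_I
\]
as functions of $\zeta$. For $\zeta,\zeta'$ in a compact subset of $\C\setminus\R$ and $\lambda\in\R$,
\begin{equation}\label{dom}
\Big|\frac1{\lambda-z}-\frac1{\lambda-z'}\Big|\le C\im\frac1{\lambda-E-\ii/n}.
\end{equation}
By \eqref{weak} and \eqref{dom}, these random analytic functions are tight. Pass to a subsequence along which they converge in distribution, jointly with $(\mu_n,E)$. Call the limits $s,s^\circ,g,\sigma,y,q,p$, in the same order. From \eqref{schur},
\[
g=-\frac1{E+\sigma},\qquad p=-gy,\qquad s=s^\circ+\frac{g'}g .
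\]
The representing measure of the Herglotz function $s$ is the limit $\Xi$ of the point processes in Theorem \ref{main}. Since $E$ has a density, the law of $s$ given $(\mu,E)$ is invariant under real translations.

Put $h=-2\re m_\mu(E)$ and $\mathcal X=\sigma(\mu,E,s)$. We record three facts.

\smallskip
(F1) As $\ell\to\infty$, each of $s(\ii\ell)$, $s^\circ(\ii\ell)$ and $y(\ii\ell)$ tends to $m_\mu(E)$ in probability. This follows from Proposition \ref{local} by a diagonal argument. By \eqref{CS} and \eqref{weak}, the family $\sigma(\ii\ell)$ is then tight in the open half-plane $\C^+$ on the event $\{\rho(E)>0\}$.

\smallskip
(F2) On the event that $E$ and $\sigma(\zeta)$ lie in given compact subsets of $\R$ and $\C^+$, the variable $y(\zeta)$ is bounded in $L^2$, uniformly in $\zeta\in\C^+$. Indeed, on that event $|y|\le C(|\im y|+|\im(gy)|)$. Both terms are bounded in $L^2$ by \eqref{CS} and \eqref{weak}.

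\smallskip
(F3) The differences below are integrable, and
\[
\E(g(\zeta)-g(\zeta')\mid\mathcal X)=s(\zeta)-s(\zeta'),\qquad\E(p(\zeta)-p(\zeta')\mid\mathcal X)=h\,(s(\zeta)-s(\zeta')).
\]
To see this, note that at level $n$ the differences are a.u.i., by \eqref{dom} and Proposition \ref{local}(c). Their averages over $I$ are the corresponding differences of $m$ and of $\tr\bD G$. In the latter, \eqref{QE} and \eqref{dom} allow us to replace $h_k$ first by $\xi_\eta(\lambda_k)$ and then by $\xi_\eta(E)$. This last variable is bounded in $L^2$ and tends to $h$.

\smallskip
We write $f[w,\zeta]$ and $f[w,w,\zeta]$ for divided differences. Every Herglotz function $f$ satisfies
\begin{equation}\label{dd}
|f[w,\zeta]|+|\im w|\,|f[w,w,\zeta]|\le2\Big(\frac{\im f(w)}{\im w}\,\frac{\im f(\zeta)}{\im\zeta}\Big)^{1/2}.
\end{equation}
On smooth functions of finitely many values of $s$, define a derivation by
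\[
\mathcal S_\zeta\,s(w)=2s[w,w,\zeta],
\]
where $\overline{s(w)}$ is treated as $s(\bar w)$.

\begin{proposition}\label{loop}
Let $F$ be a smooth compactly supported function of finitely many values of $s$, and let $\zeta\notin\R$. Almost surely on $\{\rho(E)>0\}$,
\[
\E\Big[\Big((s(\zeta)+h/2)^2+\pi^2\rho(E)^2+s'(\zeta)\Big)F+\mathcal S_\zeta F\ \Big|\ \mu,E\Big]=0 .
\]
\end{proposition}

\noindent\textbf{Proof.} \emph{Step 1: a local identity for one row.} Let $\Theta$ be a smooth compactly supported function of $E$, of finitely many integrals $\int\varphi\,d\mu$, and of the values of $s^\circ,\sigma,\sigma'$ at finitely many points $w_a\in\C^+$, one of which is $\ii$.

Let $\mathcal E_\zeta$ be the derivation that fixes $E,\mu,s^\circ$ and satisfies $\mathcal E_\zeta\sigma(w)=2\sigma[w,\zeta]$. Put $Y=y-s^\circ$. We claim that
\begin{equation}\label{RS}
\E\big[(Y(\zeta)-Y(\zeta'))\Theta\big]=\E\big[\mathcal E_\zeta\Theta-\mathcal E_{\zeta'}\Theta\big].
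\end{equation}

At level $n$, use the spectral distribution of the minor in place of $\mu$. Then $\Theta$ is a smooth function of $\bx$ when the minor is fixed. Let $A=R(z)-R(z')$ and $Q=\im R(E+\ii/n)$. By \eqref{dom}, $|A|\le CQ$. Applying \eqref{stein} to each entry of the row gives
\begin{equation}\label{RSn}
\E\big[\langle\bd,A\bx\rangle\Theta\big]=\frac1n\E\sum_jD_{Ij}^2\big(A_{jj}\Theta+(A\bx)_j\,\partial_{\bx_j}\Theta\big)+O(\E\mathcal R),
\end{equation}
where $\mathcal R=n^{-3/2}\sum_j\sup|\partial_{\bx_j}^2((A\bx)_j\Theta)|$.

If $\mathcal R\neq0$, then $\Theta$ is nonzero at one of the displaced rows. This forces $\langle\bx,Q\bx\rangle+\Tr Q/n\le C$. Put
\[
r_j=Q_{jj}+\sum_a|R_{jj}(E+w_a/n)| .
\]
Since $R^*R\le CnQ$ at each of the points involved, we have $r_j^2\le CnQ_{jj}$. For the same reason there are numbers $a_j,b_j$ such that, for all the displacements of $\bx_j$,
\begin{gather*}
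|(A\bx)_j|\le a_j\le CQ_{jj}^{1/2},\qquad|\partial_{\bx_j}\Theta|\le b_j,\qquad|\partial_{\bx_j}^2\Theta|\le C(b_j^2+r_j),\\
\sum_j(a_j^2+b_j^2)\le Cn .
\end{gather*}
With $\theta_n=n^{-2}\sum_jr_j^2$, we obtain
\[
\mathcal R\le Cn^{-3/2}\sum_j(r_jb_j+a_jb_j^2+a_jr_j)\le C(\theta_n^{1/2}+\theta_n^{1/4}).
\]
The variable $r_J^2/n$ is a.u.i. by Proposition \ref{local}(c). It tends to zero in probability by \eqref{weak}. Hence $\E\theta_n\to0$, and $\E\mathcal R\to0$.

Next we replace $D_{Ij}^2$ by $1$ in \eqref{RSn}. The normalized sum there is bounded, so convergence in probability is enough. Let $W_I$ be the diagonal matrix with entries $W_{Ij}$. We use \eqref{schur}, the tightness of $G_{II}^{\pm1}$, and Cauchy's formula for the terms coming from $\sigma'$. They reduce the matter to showing that, for all fixed $\zeta,\zeta'$,
\[
\frac1n\Tr W_I(G(z)-G(z'))\to0,\qquad\frac1n\langle G(z)e_I,W_IG(z')e_I\rangle\to0\quad\text{in probability.}
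\]

Expand in eigenvectors. Those with $n|\lambda_k-E|>L$ contribute $O(1/L)$ in expectation to $n^{-1}\Tr|G(z)-G(z')|$ and to $n^{-1}|G(z)e_I|^2$. The number of the others is tight, and they satisfy $n\psi_k(j)^2\le C_L\im G_{jj}(E+\ii/n)$. For any two of them, $\langle\psi_k,W_I\psi_l\rangle\to0$ by \eqref{avg} and Proposition \ref{local}(c). This proves both convergences.

With unit weights, the right side of \eqref{RSn} becomes
\[
\E\big[(s^\circ(\zeta)-s^\circ(\zeta'))\Theta+(\mathcal E_\zeta-\mathcal E_{\zeta'})\Theta\big]
\]
in the limit. The integrand on the left side is bounded in $L^2$. So \eqref{RS} holds.

By a monotone class argument, $\Theta$ may be multiplied by any bounded function of $(\mu,E)$. From now on all test functions contain such a factor. It is supported in $\{\rho(E)>0\}$ and in a set where $E$ and $m_\mu(E)$ are bounded.

\emph{Step 2: sending $\zeta'$ to infinity.} Suppose that $\sigma(\ii)$ stays in a compact subset of $\C^+$ on the support of $\Theta$. By the Schwarz--Pick lemma, the same is true of $\sigma(w)$ for each $w\in\C^+$.

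Apply \eqref{RS} with $\zeta'=\ii\ell$ to $\Theta\chi_\ell$, where $\chi_\ell=\chi(\sigma(\ii\ell),s^\circ(\ii\ell))$ and $\chi\in C_c^\infty(\C^+\times\C)$. By \eqref{dd}, the terms containing $\mathcal E_{\ii\ell}$ or a derivative of $\chi_\ell$ are $O(\ell^{-1/2})$. By (F1) and (F2), $\E(Y(\ii\ell)\Theta\chi_\ell)\to0$. Let $\ell\to\infty$ and then $\chi\uparrow1$, using the tightness in (F1). We obtain
\[
\E\big[Y(\zeta)\Theta-\mathcal E_\zeta\Theta\big]=0 .
\]

Now replace $\Theta$ by $g(\zeta)\Theta$, and put $\mathcal D_\zeta=g(\zeta)\mathcal E_\zeta$. From $g=-1/(E+\sigma)$ and $s=s^\circ+g'/g$ we get
\begin{gather}
\E\big[(p+gs+g')(\zeta)\,\Theta+\mathcal D_\zeta\Theta\big]=0,\label{rowid}\\
\mathcal D_\zeta g(w)=2g(w)\,g[w,\zeta],\qquad\mathcal D_\zeta s(w)=2g[w,w,\zeta].\notag
\end{gather}

\emph{Step 3: averaging over the row.} We know only that differences of $g$ and of $p$ are integrable, so we combine three points. Let $(\zeta_1,\zeta_2,\zeta_3)=(\zeta,\ii\ell,-\ii\ell)$. Put $c_1=1$, and define $c_2,c_3$ by
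\[
\sum_ac_a=0,\qquad\sum_ac_as(\zeta_a)=0 .
\]
These are smooth functions of $s(\zeta)$ and $s(\ii\ell)\in\C^+$. Let $F_\ell=F\chi(s(\ii\ell))$ with $\chi\in C_c^\infty(\C^+)$.

Sum over $a$ the identities \eqref{rowid} at $\zeta_a$, with $\Theta=c_aF_\ell\,\theta(g(\ii))$. Here
\[
\theta(g)=\theta_0(|g|/L)\big(1-\theta_0(\im g/\varepsilon)\big),
\]
where $\theta_0$ is smooth, equals $1$ on $[0,1]$, and vanishes on $[2,\infty)$. Since $|\mathcal D_{\zeta_a}g(\ii)|\le C|g(\ii)|\im g(\ii)$, we have
\[
|\mathcal D_{\zeta_a}\theta|\le C\im g(\ii)\,\mathbf 1_{\{|g(\ii)|\ge L\}}+CL\,\mathbf 1_{\{\im g(\ii)\le2\varepsilon\}} .
\]
This tends to zero in $L^1$ as $\varepsilon\to0$ and then $L\to\infty$.

By the choice of the $c_a$, all the other terms are combinations of differences and derivatives of $g$ and $p$, with bounded $\mathcal X$-measurable coefficients. So we can remove $\theta$ by dominated convergence, and then apply (F3). The result is
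\[
\sum_a\E\big[c_aF_\ell\,(s^2+hs+|m_\mu(E)|^2+s')(\zeta_a)+\mathcal S_{\zeta_a}(c_aF_\ell)\big]=0 .
\]
The constant $|m_\mu(E)|^2$ could be added because $\sum_ac_a=0$.

The polynomial $s^2+hs+|m_\mu(E)|^2=(s+h/2)^2+\pi^2\rho(E)^2$ vanishes at $m_\mu(E)$ and at its conjugate. By (F1) and \eqref{dd}, the terms with $a=2,3$ and the derivative of $\chi(s(\ii\ell))$ therefore tend to zero as $\ell\to\infty$. Letting $\chi\uparrow1$ completes the proof. $\lozenge$

\subsection{Proofs of Theorems \ref{main} and \ref{ratios} and of Corollary \ref{gaps}}

Condition on $(\mu,E)$. If $\rho(E)=0$, then $\im s(\ii\ell)\to0$ by (F1). The stationary process $\Xi$ thus has density zero, and it is empty.

If $\rho=\rho(E)>0$, then by Proposition \ref{loop} the function
\[
v(\zeta)=\rho^{-1}\big(s(\zeta/\rho)+h/2\big)
\]
satisfies the hypotheses of Proposition \ref{unique}. That proposition shows that the law of its poles is the same for all fields.

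The diagonal of $H$ has been used only through the bound $\E H_{ii}^2=O(1/n)$. So everything above applies to the GOE, and the common law is $\Sine(1)$. This proves Theorem \ref{main}.

For Theorem \ref{ratios}, write the average as $U_n=n^{-1}\sum_kO_k$. Pass to a subsequence along which $(U_n,\mu_n,E,\sum_k\delta_{n(\lambda_k-E)})$ converges to some $(U,\mu,E,\Xi)$. The law of $\Xi$ given $(U,\mu,E)$ is stationary, and its average over $U$ is the ergodic law $\Sine(\rho(E))$. Hence it is equal to that law.

Take $a,\chi\in C_c(\R)$ with $\int\chi=1$. Then
\[
\frac1n\sum_ka(\lambda_k)O_k=\int a(x)\sum_k\chi(n(\lambda_k-x))\,O_k\,dx+o(1).
\]
The inner sum is a function of the rescaled configuration which is almost surely continuous at $\Xi$. It is bounded by $C\im m(x+\ii/n)$, which is a.u.i. by Proposition \ref{local}(c).

Multiply by $f(U_n)$, with $f$ bounded and continuous, and take expectations. Let $n\to\infty$ and then $a\uparrow1$. We obtain $\E(Uf(U))=c\,\E f(U)$, where $c$ is the Palm expectation of $O$ under $\Sine(1)$. So $U=c$ almost surely. The GOE has the same limit, so $c=O_{\rm GOE}$.

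The same argument, with $O_k=O(\lambda_k,n(\lambda_{k+1}-\lambda_k))$, proves Corollary \ref{gaps}. $\lozenge$

\section{Technical Results}

The first lemma is the only place where \eqref{A2} is used.

\begin{lemma}\label{cut}
$\E\|W\|^2=o(n^2)$.
\end{lemma}

\noindent\textbf{Proof.} It suffices to treat the strictly lower triangular part $V$ of $W$. Split its rows into consecutive blocks $V_1,V_2,\dots$ of $b$ rows. Then $\|V\|^2\le\sum_l\|V_lV_l^T\|$.

Let $c(k)=\operatorname{Cov}(D_{(0,0)}^2,D_{(k,0)}^2)$. By the ergodic theorem in the second coordinate, the entry $(i,i')$ of $V_lV_l^T$ equals $i\,c(i-i')+o(n)$ in $L^1$, uniformly in $l$. Hence
\[
\limsup_nn^{-2}\E\|V\|^2\le\frac1b\sum_{|k|<b}|c(k)| .
\]
The right side tends to zero as $b\to\infty$, by weak mixing in the first coordinate. $\lozenge$

\begin{lemma}\label{row}
Let $\eta_n\to0$ with $n\eta_n\to\infty$, and put $z_n=E+\ii\eta_n$. Then
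\[
\E|(y_I-\bar y_I)(\ii+\ii\eta_n)|+\E|\im(y_I-\bar y_I)(z_n)|\to0 .
\]
For every $\varepsilon>0$ there is a constant $C_\varepsilon$ such that
\[
\limsup_n\E\big(\im q_I(z_n)-C_\varepsilon\im m(z_n)\big)^+\le\varepsilon .
\]
\end{lemma}

\noindent\textbf{Proof.} Fix the row $i$ and an integer $k$. Let $u_j$ be the site of the entry $(i,j)$, for $j\ne i$. Let $\mathcal G_u^k$ be generated by $X_u\mathbf 1_{\{|X_u|>K\}}$ and by the $X_v$ with $0<|v-u|_\infty<k/2$. By martingale convergence,
\[
\varepsilon_k:=\|\E(X_0\mid\mathcal G_0)-\E(X_0\mid\mathcal G_0^k)\|_2\to0 .
\]

For a residue $r$ modulo $k$, the sites $u_j$ with $j\equiv r$ are at mutual distance at least $k/2$. Let $\mathcal H_r$ be generated by the variables at all the other sites, and by the $X_{u_j}\mathbf 1_{\{|X_{u_j}|>K\}}$ with $j\equiv r$. For $j\equiv r$ put
\[
\tilde D_j=X_{u_j}-\E\big(X_{u_j}\mid\mathcal H_r;\ X_{u_l},\ l<j,\ l\equiv r\big).
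\]
These are martingale differences bounded by $2K$. The conditioning field lies between $\mathcal G_{u_j}^k$ and $\mathcal G_{u_j}$. Therefore
\[
\|\tilde D_j-D_{u_j}\|_2\le\varepsilon_k,\qquad\|X_{u_j}-\E(X_{u_j}\mid\mathcal G_{u_j}^k)-\tilde D_j\|_2\le\varepsilon_k .
\]

Let $d_r$ be the vector with coordinates $n^{-1/2}\tilde D_j\mathbf 1_{\{j\equiv r\}}$. Then $\bx=d_r+b_r+w_r$, where $b_r$ is $\mathcal H_r$-measurable and
\[
\E|b_r|^2\le C,\qquad\sum_r\E|w_r|^2\le\varepsilon_k^2,\qquad\E\Big|\bd-\sum_rd_r\Big|^2\le\varepsilon_k^2,\qquad\sum_r|d_r|^2\le4K^2 .
\]

Let $A$ be $R(\ii+\ii\eta_n)$ or $\im R(z_n)$. In both cases the average of $|\langle a,Ab\rangle|$ over $E$ is at most $|a||b|$, and the average of $|Ab|^2$ is at most $|b|^2/\eta_n$. By the first bound,
\[
\E\Big|\langle\bd,A\bx\rangle-\sum_r\langle d_r,A(d_r+b_r)\rangle\Big|\le C\varepsilon_k .
\]

The matrix $A$ is measurable with respect to $\mathcal H_r$ and $E$. So $\langle d_r,Ab_r\rangle$ and the off-diagonal part of $\langle d_r,Ad_r\rangle$ are sums of martingale differences. Their second moments are at most $C\E|Ab_r|^2/n$ and $C\E\|A\|_{\rm HS}^2/n^2$. Both are $O(1/(n\eta_n))$.

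The diagonal parts add up to $n^{-1}\sum_j\tilde D_j^2A_{jj}$. Replacing $\tilde D_j^2$ by $D_{ij}^2$ costs $C\varepsilon_k$ in $L^1$. Replacing $R$ by $G$ costs $O(1/(n\eta_n))$, by \eqref{CS}. Letting $n\to\infty$ and then $k\to\infty$ proves the first assertion.

For the second assertion take $A=\im R(z_n)\ge0$, and put $w=\bd-\sum_rd_r$. Then
\[
\langle\bd,A\bd\rangle\le2\langle w,Aw\rangle+2k\sum_r\langle d_r,Ad_r\rangle .
\]
The first term has mean at most $2\varepsilon_k^2$. By the estimates above, the second is at most $8kK^2\im m(z_n)$ plus a term that tends to zero in $L^1$. $\lozenge$

\bigskip
In the last result, $\mathcal S_\zeta$ acts on functions of $v$ by $\mathcal S_\zeta v(w)=2v[w,w,\zeta]$.

\begin{proposition}\label{unique}
Let $v$ be a random Herglotz function whose law is invariant under real translations. Suppose that its representing measure is a sum of unit masses $\sum_k\delta_{x_k}$, with repetitions allowed. Assume that
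\begin{equation}\label{LE}
\E\big[(v(\zeta)^2+\pi^2+v'(\zeta))F+\mathcal S_\zeta F\big]=0
\end{equation}
for all $\zeta\notin\R$ and all smooth compactly supported functions $F$ of finitely many values of $v$. Then the law of $\sum_k\delta_{x_k}$ is uniquely determined.
\end{proposition}

\noindent\textbf{Proof.} \emph{Step 1: rigidity.} Let $\zeta=\ii t$ and $P=v(\zeta)^2+\pi^2$. For an integer $q\ge1$ and $\varepsilon>0$ take
\[
F=\omega\bar P|P|^{2q-2},\qquad\omega=(1+\varepsilon|P|^2)^{-q-1}.
\]
This function decays fast enough to be admissible in \eqref{LE}, by dominated convergence. We have $|v'|\le|v|/t$ and $|v|^2\le|P|+\pi^2$, and the second divided differences are at most $|v|/t^2$. Hence
\[
\E\,\omega|P|^{2q}\le C_q\,\E\,\omega\Big(t^{-1}|P|^{2q-1}(1+|P|^{1/2})+t^{-2}|P|^{2q-2}(1+|P|)\Big).
\]
Apply Young's inequality and let $\varepsilon\to0$. This gives $\|P\|_{2q}\le C_q(t^{-1}+t^{-2})$.

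Since $\im v\ge0$, we have $|v-\ii\pi|\le\min(|P|/\pi,|P|^{1/2})$. By stationarity,
\begin{equation}\label{rig}
\|v(x+\ii t)-\ii\pi\|_q\le C_q/t\qquad(x\in\R,\ t>0).
\end{equation}

For $L\ge1$, integrate $v-\ii\pi$ along the three upper sides of the rectangle $[0,L]\times[0,L]$. On the vertical sides, the part below height one contributes at most $C(1+|v(\ii)|+|v(L+\ii)|)$ to the imaginary part. By \eqref{rig}, the number of points in $[0,L]$ differs from $L$ by at most $C_q\log(2+L)$ in $L^q$.

Label the points increasingly, with $x_0<0<x_1$. It follows that, for every $\varepsilon>0$, the variable
\begin{equation}\label{Ups}
\Upsilon=\sup_{k\in\Z}\frac{|x_k-k|}{(1+|k|)^\varepsilon}
\end{equation}
has moments of all orders. Moreover $v(\zeta)=\lim_L\sum_{|k|\le L}(x_k-\zeta)^{-1}$. Indeed, the two sides have the same poles and both tend to $\ii\pi$ at $\ii\infty$. Infinite sums below are understood in this symmetric sense.

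\emph{Step 2: the conditional laws.} For a smooth function $\phi$ put
\[
\nabla_\phi=\sum_k\phi(x_k)\partial_k,\qquad\mathcal A\phi=\sum_k\phi'(x_k)+\frac12\sum_{k\ne l}\frac{\phi(x_k)-\phi(x_l)}{x_k-x_l}.
\]
At coinciding points the quotient is read as $\phi'(x_k)$. For $\phi(x)=(x-\zeta)^{-1}$ we have $v(\zeta)^2+v'(\zeta)=-2\mathcal A\phi$ and $\mathcal S_\zeta=-2\nabla_\phi$.

By the Helffer--Sj\"ostrand formula, every $\phi\in C_c^\infty$ can be written as
\[
\phi(x)=\int\frac{\beta(\zeta)}{x-\zeta}\,d^2\zeta,
\]
where $\beta$ has compact support, $\int\beta=0$ and $|\beta|\le C|\im\zeta|^3$. Integrating \eqref{LE} against $\beta$ gives
\begin{equation}\label{IBP}
\E\big[\nabla_\phi F+F\,\mathcal A\phi\big]=0 .
\end{equation}
By the same formula and \eqref{rig}, this extends to smooth functions $F$, with bounded derivatives, of finitely many sums $\sum_k\varphi_j(x_k)$ with $\varphi_j\in C_c^\infty$.

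Let $\Lambda$ be a bounded open interval containing the support of $\phi$. The derivation $\nabla_\phi$ annihilates the sums for which $\varphi_j$ is constant on an interval containing that support. These sums determine the configuration outside $\Lambda$ and the number $N$ of points in $\Lambda$. So \eqref{IBP} holds for the conditional law $Q$ of the interior points given these data. By polynomial approximation, it holds for all symmetric $F\in C^1(\bar\Lambda^N)$.

We first exclude multiple points. Suppose $N\ge2$. Let $\bar x$ be the mean of the interior points, and let $r^2=\sum_{x_k\in\Lambda}(x_k-\bar x)^2$. Take
\[
F=\theta(r^2/\varepsilon)\,\theta_1(\bar x),
\]
with nonnegative smooth cutoffs such that $\theta(0)=1$ and $\theta_1$ is supported in $\Lambda$. Take $\chi\in C_c^\infty(\Lambda)$ equal to $1$ near the support of $\theta_1$.

Write \eqref{IBP} for the pair $(\phi,F)=(x\chi(x),F)$, and subtract \eqref{IBP} for the pair $(\chi,\bar xF)$. For small $\varepsilon$ this gives
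\[
\int\Big[\Big(N-1+\binom N2+O(r)\Big)F+2\,\frac{r^2}\varepsilon\,\theta'\Big(\frac{r^2}\varepsilon\Big)\theta_1(\bar x)\Big]dQ=0 .
\]
Letting $\varepsilon\to0$ shows that $Q(r=0)=0$. A multiple point could be isolated in a rational interval, so almost surely there is none.

Now localize $F$ near a configuration of distinct points. Take $\phi=1$ near $x_k$ and $\phi=0$ near the other points. Then \eqref{IBP} says that, in the sense of distributions,
\[
\partial_kQ=\Big(\sum_{l\ne k}\frac1{x_k-x_l}\Big)Q .
\]
The set of increasing configurations is connected, so this determines $Q$.

Take $\Lambda=(0,L)$ and let $L\to\infty$. For each integer $N\ge4$, put $\mathcal I=\{2,\dots,N-1\}$. We conclude that, given the other points, $(x_k)_{k\in\mathcal I}$ has a density $e^{-U}$ on the simplex $x_1<x_2<\dots<x_N$, with
\begin{equation}\label{force}
\partial_kU=-\sum_{l\ne k}\frac1{x_k-x_l}.
\end{equation}
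This density is Lipschitz and vanishes on the boundary of the simplex.

\emph{Step 3: a coupling.} Let $x$ and $\tilde x$ be the point configurations of two solutions. Sample their points with labels outside $\mathcal I$ independently. Apply to each configuration the affine map that sends its points with labels $1$ and $N$ to $1$ and $N$. Call the images $a$ and $\tilde a$.

Formula \eqref{force} is invariant under affine maps. So the interior points have conditional densities $e^{-U}$ and $e^{-\tilde U}$ of the form \eqref{force}, on the same simplex. Couple them by the Brenier map $\tilde a=\nabla\varphi(a)$.

Let $\mathsf H$ be the Alexandrov Hessian of the convex function $\varphi$. The inverse map has derivative $\mathsf H^{-1}$ almost everywhere (McCann, 1997). The singular part of the distributional Hessian is nonnegative. Integrating by parts, conditionally on the exterior points, we get
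\[
\E\langle\nabla U(a),a\rangle=N-2,\qquad\E\langle\nabla U(a),\tilde a\rangle\ge\E\Tr\mathsf H .
\]
The same relations hold for $\tilde U$, with $\mathsf H^{-1}$ in place of $\mathsf H$. Since $\Tr(\mathsf H+\mathsf H^{-1})\ge2(N-2)$,
\[
\E\langle\nabla U(a)-\nabla\tilde U(\tilde a),a-\tilde a\rangle\le0 .
\]
Put $\delta_l=a_l-\tilde a_l$ and $c_{kl}=((a_k-a_l)(\tilde a_k-\tilde a_l))^{-1}>0$. The last inequality reads
\begin{equation}\label{mono}
\E\Big[\sum_{k\in\mathcal I}\delta_k\sum_{l\ne k}c_{kl}(\delta_k-\delta_l)\ \Big|\ \text{exterior points}\Big]\le0 .
\end{equation}

Fix a small $\varepsilon>0$. Let $\Omega_N$ be the event that both configurations satisfy
\[
|x_l-l|\le N^\varepsilon(1+|l|)^\varepsilon\ \text{ for all }l\notin\mathcal I,\qquad x_1-x_0\ge N^{-\varepsilon},\qquad x_{N+1}-x_N\ge N^{-\varepsilon}.
\]
This event depends only on the exterior points. By stationarity and simplicity, the expected proportion of gaps smaller than $t$ tends to zero with $t$. Together with \eqref{Ups}, this shows that $\P(\Omega_N)\to1$ along a sequence of values of $N$.

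On $\Omega_N$ we have, for $l\notin\mathcal I$,
\[
|a_l-l|+|\tilde a_l-l|\le CN^{2\varepsilon}(1+|l|/N).
\]
By \eqref{Ups}, the variable $\Gamma=1+\max_{k\in\mathcal I}(|a_k-k|+|\tilde a_k-k|)$ satisfies $\E(\Gamma;\Omega_N)\le CN^{2\varepsilon}$.

We bound from below the terms of \eqref{mono} with $l\notin\mathcal I$, on the event $\Omega_N$.

The terms with $l=1$ or $l=N$ are nonnegative, because $\delta_1=\delta_N=0$.

For the other $l$ with $|l|\le N^{3/2}$, we use
\[
\delta_k(\delta_k-\delta_l)\ge-\delta_l^2/4,\qquad2c_{kl}\le(a_k-a_l)^{-2}+(\tilde a_k-\tilde a_l)^{-2}.
\]
A unit interval contains at most $C\Gamma$ interior points. So, if $d_l$ is the distance from $a_l$ to $[1,N]$,
\[
\sum_{k\in\mathcal I}(a_k-a_l)^{-2}\le C\Gamma\big(d_l^{-2}+\min(d_l^{-1},Nd_l^{-2})\big).
\]
Here $d_l\ge N^{-\varepsilon}/2$ and $d_l\ge\frac12\operatorname{dist}(l,[1,N])-CN^{2\varepsilon}$. The same bounds hold for $\tilde a$. Multiplying by $\delta_l^2$ and summing over $l$, we see that these terms add up to at least $-C\Gamma N^{1/2+4\varepsilon}$.

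For $|l|>N^{3/2}$, pair $l$ with $-l$. This gives $|\sum_{|l|>N^{3/2}}(a_k-a_l)^{-1}|\le CN^{-1/2}$, and likewise for $\tilde a$. These terms add up to at least $-C\Gamma N^{1/2}$.

It now follows from \eqref{mono} that
\[
\E\Big[\sum_{k<l\text{ in }\mathcal I}c_{kl}(\delta_k-\delta_l)^2;\ \Omega_N\Big]\le CN^{1/2+6\varepsilon}.
\]
Also $\sum_{k=2}^{N-2}c_{k,k+1}^{-1}\le CN\Gamma$. By the Cauchy--Schwarz inequality,
\[
\E\Big[\sum_{k=2}^{N-2}|\delta_{k+1}-\delta_k|;\ \Omega_N\Big]\le CN^{3/4+4\varepsilon}=o(N).
\]
The two affine maps have slopes tending to one. Hence, along our sequence and under these couplings,
\begin{equation}\label{match}
\frac1N\sum_{k=1}^N\big|(x_{k+1}-x_k)-(\tilde x_{k+1}-\tilde x_k)\big|\to0\quad\text{in probability.}
\end{equation}

Finally let $f\ge0$ be continuous with compact support, and put $O_t=\exp(-\sum_lf(x_l-t))$. The integral of $O_t$ over $[x_k,x_{k+1}]$ is a continuous function of the neighboring gaps. By stationarity, very small and very large gaps have a negligible effect on the average of $O_t$ over $[0,N]$. So \eqref{match} implies that the averages $N^{-1}\int_0^NO_t\,dt$ for $x$ and for $\tilde x$ differ by a quantity that tends to zero in probability.

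By stationarity, the expectations of these averages are the Laplace functionals of the two processes at $f$. Hence the two processes have the same law. $\lozenge$

\end{document}
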